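\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\euc}{\omega_{\mathrm{euc}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[The basin of attraction of a K\"ahler-Ricci expander]{The basin of attraction of an asymptotically conical K\"ahler-Ricci expander}
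\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which metrics in the K\"ahler class of an asymptotically conical gradient K\"ahler-Ricci expander converge to it, locally smoothly, under the normalized K\"ahler-Ricci flow. They are exactly the metrics whose blow-downs converge to its asymptotic cone in the sense of currents. We assume no symmetry, no curvature bound, no uniform equivalence with the soliton and no rate of decay. The same result holds for cones with a merely continuous potential.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $(M,g,X)$ be an asymptotically conical gradient K\"ahler-Ricci expander, or \emph{AC expander} for short. This means that $g$ is a complete K\"ahler metric on a complex manifold $(M,J)$ of dimension $n\ge2$, that $X=\nabla^gf$ is real holomorphic, that
\begin{equation}\label{soliton}
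\tfrac12\mathcal L_Xg=\Ric(g)+g,
\end{equation}
and that $|\nabla^k\Rm(g)|=O(d_g(p,\cdot)^{-2-k})$ for all $k\ge0$. Examples are the Gaussian soliton and Cao's solitons on $\C^n$, and the Feldman--Ilmanen--Knopf solitons on $\mathcal O_{\mathbb P^{n-1}}(-k)$, $k>n$.

Write $\omega$ for the K\"ahler form of $g$, and $\Psi_\lambda$ for the flow of $X$ at time $\frac12\log\lambda$. If $(\omega_t)_{t\ge0}$ solves the K\"ahler-Ricci flow $\partial_t\omega_t=-\Ric(\omega_t)$, then its \emph{normalization}
\begin{equation}\label{normalization}
\tilde\omega(\tau):=e^{-\tau}\Psi_{e^\tau}^*\,\omega_{e^\tau-1}
\end{equation}
solves $\partial_\tau\tilde\omega=\frac12\mathcal L_X\tilde\omega-\Ric(\tilde\omega)-\tilde\omega$. The fixed points of this equation are the expanding solitons with vector field $X$.

L.~Chen \cite{C1} proved that $\tilde\omega(\tau)$ converges to an AC expander when $\omega_0=\omega+\ddb\psi_0$ satisfies his Condition II. Such a metric is $JX$-invariant, is uniformly equivalent to $\omega$, and approaches a K\"ahler cone at a quadratic rate with all derivatives. Our purpose is to replace these hypotheses by a necessary and sufficient one.

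\subsection{Main results}
Throughout, the initial datum is an arbitrary smooth K\"ahler form
\begin{equation}\label{data}
\omega_0=a_0\,\omega+\ddb\psi_0,\qquad a_0>0,\quad \psi_0\in C^\infty(M;\R).
\end{equation}
It need not be complete. In the three examples above $H^1(M,\mathcal O)=0$ and $[\omega]$ spans $H^2(M;\R)$, so \emph{every} K\"ahler form on $M$ is of this type.

\subsubsection{Statement of main theorems}
\begin{mtheorem}[Convergence theorem]\label{A}
Let $(M,g,X)$ be an AC expander and let $P$ be a cone potential (Definition \ref{cone}). There is a complete expanding K\"ahler-Ricci soliton $(M,g_P,X)$ such that, for every $\omega_0$ as in \eqref{data}, the following are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item As $\lambda\to\infty$, the blow-downs $\lambda^{-1}\Psi_\lambda^*\omega_0$ converge to $\ddb P$ as currents on $M$.
\item There is an immortal maximal solution (Definition \ref{maximal}) starting from $\omega_0$, and its normalization converges to $g_P$ in $C^\infty_\loc(M)$ as $\tau\to\infty$.
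\end{enumerate}
Moreover, every AC expander $(M,g',X)$ equals $g_P$ for $P=r'^2/2$, where $r'$ is the radial function of its asymptotic cone. Conversely, $g_P$ is an AC expander whenever $P$ is smooth, strictly plurisubharmonic and $JX$-invariant on $\{P>0\}$.
\end{mtheorem}

In terms of the potential, this gives the following stability statement.

\begin{mcor}\label{B}
Let $\omega_0=\omega+\ddb\psi_0$ be a K\"ahler form on an AC expander.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\int_{\{f<s\}}|\psi_0|\,\omega^n=o(s^{n+1})$ as $s\to\infty$, then the normalized maximal solution converges to $g$ in $C^\infty_\loc(M)$.
\item If $\psi_0$ is bounded, then this solution is complete for $\tau>0$, and there is $\tau_0$ such that
\[
\sup_M|(\nabla^g)^k(\tilde\omega(\tau)-\omega)|_g\le C_ke^{-\tau}\qquad\text{for all }k\ge0,\ \tau\ge\tau_0 .
\]
\end{enumerate}
\end{mcor}

Shi's theorem does not apply to our initial data, so even short time existence needs a proof.

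\begin{mtheorem}[Long time existence theorem]\label{C}
Suppose that $\omega_0$ satisfies condition \textnormal{(i)} of Theorem \ref{A} for some cone potential. Then a smooth maximal solution starting from $\omega_0$ exists on $M\times[0,\infty)$. Every solution starting from $\omega_0$ that is complete for $t>0$ is a restriction of it. The maximal solution is itself complete for $t>0$ if, for some $c,\gamma>0$, one of the two inequalities
\begin{equation}\label{growth}
\omega_0\ge cf^{\gamma-1}\omega\qquad\text{or}\qquad a_0f+\psi_0\ge cf^\gamma
\end{equation}
holds outside a compact set.
\end{mtheorem}

\begin{remark}
The convergence in Theorem \ref{A} cannot be made uniform. Example \ref{example} is a complete solution that converges to the Gaussian soliton but is not uniformly equivalent to it at any time. In particular, the weighted convergence estimates of \cite{C1} do not hold on the whole basin of attraction.
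\end{remark}

\begin{remark}
Three points are not settled here. We do not treat K\"ahler forms that are not of the form \eqref{data}. We do not prove completeness of the maximal solution without \eqref{growth}. Finally, weak convergence of the blow-downs is necessary for convergence to \emph{any} K\"ahler metric (Proposition \ref{converse}), but we prove it sufficient only for limits as in Definition \ref{cone}.
\end{remark}

\subsubsection{Cones and solutions}
We abbreviate plurisubharmonic to psh.

\begin{definition}[Cone potential]\label{cone}
A \emph{cone potential} is a continuous proper psh function $P\colon M\to[0,\infty)$ with $P\circ\Psi_\lambda=\lambda P$ for all $\lambda>0$.
\end{definition}

A cone potential need not be $JX$-invariant, and $X$ need not be a gradient for $g_P$. The current $\ddb P$ may be singular and degenerate, as it is for $P=\max_j|z_j|^2$ on the Gaussian soliton.

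\begin{definition}[Maximal solution]\label{maximal}
A smooth solution $(\omega_t)_{0\le t<T}$ is \emph{maximal} if $R:=\tr_{\omega_t}\Ric(\omega_t)\ge-n/t$ and if every smooth solution $\omega'_t$ on $M$ with the same initial metric satisfies
\[
\int_0^t\log\frac{(\omega_s')^n}{\omega_s^n}\,ds\le0
\]
as long as both exist.
\end{definition}

Two maximal solutions with the same initial metric coincide on their common interval of existence. Every complete solution is maximal (Proposition \ref{completemax}). So Theorem \ref{A} applies to all complete immortal solutions with initial datum \eqref{data}, including those of \cite{C1}.

\subsection{Earlier stability results}
Chau and Schn\"urer \cite{CS} proved stability of Cao's expanders under decaying perturbations of the potential, and \cite{C1} treats all AC expanders. The closest statement to Theorem \ref{A} is in Chen's later paper \cite{C2}. There the flow is shown to be asymptotically self-similar if and only if the blow-downs of $\omega_0$ converge smoothly away from the exceptional set. The metric $\omega_0=\omega+\ddb\psi_0$ is assumed to be $JX$-invariant, to have bi-Lipschitz constant close to $1$ at infinity with respect to $\omega$, and to satisfy scale invariant bounds on all derivatives. For existence from metrics uniformly equivalent to one of bounded curvature, see Chau and Lee \cite{CL}.

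On compact manifolds, the flow from positive currents and its continuity in the weak topology were studied by Guedj and Zeriahi \cite{GZ} and by Di Nezza and Lu \cite{DL}. In complex dimension one, Topping and Yin \cite{TY} start the flow from Radon measures, and Peachey and Topping \cite{PT} use this to classify expanders. Uniqueness of instantaneously complete K\"ahler-Ricci flows is obtained in \cite{Cur}. We do not use that result, and give a short proof of the comparison statement that we need.

\subsection{Strategy of proof}
Under condition (i), the initial potential may nearly have poles, of size $o(r^2)$ at distance $r$. These survive for a long time, so the flow cannot be compared globally with a soliton. We use two tools instead.

The first is an induction from large scales down to a given scale. It produces global pluricanonical forms that are integrable against the initial weight and are close to fixed model forms on a compact set. Each step combines H\"ormander's estimate with H\"older's inequality, as in the $L^{2/m}$ extension method of Berndtsson and P\u aun \cite{BP}. The resulting measures are of the kind used by Tsuji \cite{Ts}.

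The second is a local estimate. The forms bound the evolving metric at a point, from both sides, by the exponential of the Nash entropy there. Bamler's estimates \cite{Ba1} and a length--area argument along complex lines then bound the entropy itself. Controlling a metric through holomorphic sections is in the spirit of \cite{DS}, and controlling Lipschitz functions through the K\"ahler potential is in the spirit of \cite{Li}.

\subsection{Outline of proof}
Section \ref{S2} collects preliminaries. Section \ref{S3} discusses maximal solutions and their approximation. Theorem \ref{C} is proved in Section \ref{S4}. Theorem \ref{A} and Corollary \ref{B} are proved in Section \ref{S5}.

\section{Preliminaries}\label{S2}
We write $x_\pm=\max(\pm x,0)$. Constants $c,C>0$ may change from line to line.

\subsection{The structure of AC expanders}
By \cite[Theorem A]{CDS}, there is a resolution $\pi$ from $M$ onto a K\"ahler cone $(\mathcal C,g_{\mathcal C})$ with radial function $r$, such that $d\pi(X)=r\partial_r$ and $\lambda^{-1}\Psi_\lambda^*g\to\pi^*g_{\mathcal C}$ in $C^\infty_\loc(M\setminus E)$. Here $E$ is the preimage of the apex. On $M$, the function $r$ is continuous and proper, $\log r$ is psh, and $r\circ\Psi_\lambda=\sqrt\lambda\,r$. So $r^2/2$ is a cone potential, and every cone potential satisfies $cr^2\le P\le Cr^2$.

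We use the following standard facts (see \cite{CDS,C1,C2}). The flow of $JX$ is dense in a compact torus of holomorphic isometries. We may take $f>0$, and $f-r^2/2$ is bounded. The form $\ddb f=\omega+\Ric(\omega)$ is bounded, and outside a compact set $\ddb f\ge\frac12\omega$ and $df\neq0$. Since $\operatorname{div}X$ is bounded,
\begin{equation}\label{jac}
|\log(\Psi_\lambda^*\omega^n/\omega^n)|\le C|\log\lambda| .
\end{equation}
Composing $\log r^2$ with a convex function, we fix a smooth psh function $\ell\ge0$ on $M$ that equals $\log r^2$ outside a compact set.

\subsection{Weights}
In holomorphic coordinates, write $\log\omega^n$ for $\log\det(g_{j\bar k})$, and similarly for other K\"ahler forms. A \emph{weight of degree} $a\in\R$ is a collection $\phi$ of functions on the charts such that $\phi-a\log\omega^n$ is a function on $M$. Unless a chart has been fixed, bounds and limits of weights refer to this function. A weight is psh if it is psh in each chart.

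If $\phi$ has degree $1$, then $e^\phi$ is a measure on $M$. If $\sigma\in H^0(M,K_M^m)$, then $\log|\sigma|^2$ has degree $m$. By \eqref{soliton} we have $\omega=\ddb(f+\log\omega^n)$. Hence
\begin{equation}\label{psi}
\omega_0=\ddb\psi,\qquad \psi:=a_0(f+\log\omega^n)+\psi_0,
\end{equation}
where $\psi$ is a smooth strictly psh weight of degree $a_0$.

We use H\"ormander's estimate in the form given by Demailly \cite[Th\'eor\`eme 5.1]{De}. Let $U$ be $M$ or a sublevel set $\{r<\varrho\}$; each of these carries a complete K\"ahler metric. Let $\Theta$ be a psh weight of degree $m-1$ on $U$. Let $\xi$ be a $\bar\partial$-closed $K_M^m$-valued $(0,1)$-form, and assume $\ddb\Theta\ge c\,\omega$ near its support. Then $\bar\partial e=\xi$ has a solution with
\begin{equation}\label{hormander}
\int_U|e|^2e^{-\Theta}\le c^{-1}\int_U|\xi|_\omega^2e^{-\Theta}.
\end{equation}

\begin{lemma}[Model sections]\label{model}
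There are $m\ge2$, sections $s_0,\dots,s_N\in H^0(M,K_M^m)$ and numbers $\kappa_i\in\R$ such that $\Psi_\lambda^*s_i=\lambda^{\kappa_i}s_i$, and such that $\rho:=\frac1m\log\sum|s_i|^2$ is smooth and strictly psh on $M$. Moreover $\rho\le C(1+\ell)$.
\end{lemma}
\begin{proof}
The bundle $K_M$ is positive. By \eqref{hormander} with logarithmic poles, for large $m$ the global sections of $K_M^m$ generate $1$-jets at all points of the compact set $\{r\le1\}$. The eigenvectors of the torus span a dense subspace of $H^0(M,K_M^m)$, so finitely many eigenvectors $s_i$ already do so. Since $\mathcal L_{JX}s=i\mathcal L_Xs$ for holomorphic $s$, they are eigenvectors of $\mathcal L_X$ with real eigenvalues. Their span is invariant under all $\Psi_\lambda$, hence generates $1$-jets everywhere. The last assertion follows from homogeneity and \eqref{jac}.
\end{proof}

\subsection{Weak convergence of blow-downs}
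\begin{lemma}\label{potentials}
If condition \textnormal{(i)} holds, there are pluriharmonic functions $h_\lambda$ on $M$ such that
\[
\psi_\lambda:=\lambda^{-1}\Psi_\lambda^*\psi-h_\lambda\longrightarrow P\quad\text{in }L^1_\loc(M).
\]
\end{lemma}
\begin{proof}
It is enough to treat a sequence $\lambda\to\infty$. Cover $M$ by a locally finite family of small coordinate balls $U_\alpha$. Weakly convergent closed positive $(1,1)$-currents have local potentials that converge in $L^1_\loc$. Also, the degree $a_0/\lambda$ tends to $0$. So there are pluriharmonic $h_{\lambda,\alpha}$ on $U_\alpha$ with $\lambda^{-1}\Psi_\lambda^*\psi-h_{\lambda,\alpha}\to P$ in $L^1_\loc(U_\alpha)$. The \v Cech coboundaries $h_{\lambda,\alpha}-h_{\lambda,\beta}$ then tend to $0$ locally uniformly.

The group $H^1(M,\mathcal O)$ is finite dimensional by Grauert's theorem, since $M$ is strongly pseudoconvex. The group $H^2(M;\R)$ is finite dimensional too. By the exact sequence $0\to\R\to\mathcal O\to\mathcal{PH}\to0$, where $\mathcal{PH}$ is the sheaf of pluriharmonic functions, so is $H^1(M,\mathcal{PH})$. Thus the coboundary map from $0$-cochains to $1$-cocycles is a map of Fr\'echet spaces whose range has finite codimension. Its range is therefore closed, and the map is open onto its range. We obtain cochains $h'_{\lambda,\alpha}\to0$ with the same coboundaries as $h_{\lambda,\alpha}$. Put $h_\lambda=h_{\lambda,\alpha}-h'_{\lambda,\alpha}$.
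\end{proof}

For fixed $L>0$, both $\Psi_L^*\psi_\lambda$ and $L\psi_{L\lambda}$ tend to $LP$. Hence
\begin{equation}\label{scales}
\Psi_L^*\psi_\lambda=L\psi_{L\lambda}+h_{L,\lambda},
\end{equation}
where $h_{L,\lambda}$ is pluriharmonic and tends to $0$ in $C^\infty_\loc(M)$ as $\lambda\to\infty$.

If psh functions $\phi_j$ converge in $L^1_\loc$ to a continuous function $\phi$, then for every compact set $K$
\begin{equation}\label{psh}
\limsup_j\sup_K(\phi_j-\phi)\le0,\qquad e^{-\phi_j}\to e^{-\phi}\ \text{ in }L^1(K).
\end{equation}
The first statement is Hartogs' lemma, and the second is \cite[Main Theorem 0.2]{DK}.

\section{Maximal solutions}\label{S3}
\subsection{Reduction to a complex Monge-Amp\`ere equation}
Let $\psi$ be a smooth strictly psh weight of degree $a>0$, and let $\omega_t$ be a solution with $\omega_0=\ddb\psi$. Denote its Riemannian metric by $g_t$. Its \emph{potential} $\varphi(t):=\psi+\int_0^t\log\omega_s^n\,ds$ has degree $a+t$ and satisfies
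\begin{equation}\label{MA}
\omega_t=\ddb\varphi,\qquad\dot\varphi=\log(\ddb\varphi)^n .
\end{equation}
On relatively compact domains, solutions of \eqref{MA} of equal degree obey the usual comparison principle. The potential of $L^{-1}\Psi_L^*\omega_{Lt}$ is
\[
(S_L\varphi)(t):=L^{-1}\Psi_L^*\varphi(Lt)-nt\log L ,
\]
and this rescaling preserves maximality.

Put $\Delta=\tr_{\omega_t}\ddb$ and $\Box=\partial_t-\Delta$. Define the weight of degree $a$
\[
u:=\varphi-t\dot\varphi+nt .
\]
In every chart, $\Box\dot\varphi=0$, $\Box u=0$ and $\ddot\varphi=-R$. If $R\ge-n/t$, then $\varphi-nt\log t$ is concave in $t$. This gives
\begin{gather}
u(t)\ge\varphi(0),\qquad \dot\varphi(t)\ge\dot\varphi(t')-n\log(t'/t)\quad(0<t\le t'),\label{concave1}\\
\varphi(t)\ge(1-t)\varphi(0)+t\varphi(1)+nt\log t\quad(0<t\le1).\label{concave2}
\end{gather}

\begin{lemma}[Upper barrier]\label{upper}
Let $B$ be a coordinate ball and let $\eta$ be its complete K\"ahler metric with $\Ric(\eta)=-\eta$. Put $V_B(t)=t\log\eta^n+nt(\log t-1)$. Every smooth solution of \eqref{MA} on $\overline B\times[0,T]$ satisfies $\varphi(t)\le\sup_B\varphi(0)+V_B(t)$.
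\end{lemma}
\begin{proof}
The function $V_B(t+\eps)$ solves \eqref{MA} and tends to $+\infty$ at $\partial B$. Also $\inf_BV_B(\eps)\to0$ as $\eps\to0$. Apply the comparison principle and let $\eps\to0$.
\end{proof}

\subsection{Complete solutions}
The next lemma is the localization argument of B.-L.~Chen \cite{BLC}.

\begin{lemma}\label{MP}
Let $\omega_t$, $t\in[\delta,T]$, be a complete solution, and let $G$ be a smooth function on $M\times[\delta,T]$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\Box G\le-c(t)G_+^2$ with $c>0$ continuous, then $G(t)\le(\int_\delta^tc)^{-1}$.
\item If $G$ is bounded above, $\Box G\le0$ and $G(\delta)\le0$, then $G\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=d_{g_t}(p,\cdot)$. By \cite[Lemma 8.3]{Pe}, $\Box d\ge-C_0$ in the barrier sense where $d\ge1$. Let $\chi$ be the square of a nonincreasing cutoff function that equals $1$ near $0$. For large $k$, the function $\zeta=\chi((d+C_0t)/k)$ has compact support, $\Box\zeta\le C/k^2$ and $|\nabla\zeta|^2\le C\zeta/k^2$.

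For (a), put $A(t)=\int_\delta^tc$. At a positive maximum of $A\zeta G$,
\[
0\le c\zeta G-cA\zeta G^2+CAG/k^2 .
\]
So $A\zeta G\le1+C/k^2$, and we let $k\to\infty$. For (b), a positive maximum of $\zeta G-\eps(t-\delta)$ would give $\eps\le Ck^{-2}\sup G$, which fails for large $k$.
\end{proof}

\begin{prop}\label{completemax}
A smooth solution on $M\times[0,T)$ that is complete for $t>0$ is maximal.
\end{prop}
\begin{proof}
Since $\Box R\ge R^2/n$, Lemma \ref{MP}(a) gives $R\ge-n/t$. Let $\varphi'$ be the potential of another solution $\omega'_t$ with $\varphi'(0)=\varphi(0)$. For $\theta\in[0,1]$ define functions on $M\times[0,T)$ by
\[
x_\theta=\dot\varphi'(\theta t)-\dot\varphi(t),\qquad H_\theta=\varphi'(\theta t)-u(t)-\theta t\dot\varphi(t),\qquad I=\int_0^1(x_\theta)_+\,d\theta ,
\]
after decreasing $T$ so that both solutions exist. From $u\ge\varphi'(0)$ we get $H_\theta\le t\int_0^\theta x_{\theta'}\,d\theta'\le tI$. The arithmetic-geometric mean inequality gives
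\[
\Box H_\theta=\theta x_\theta-\tr_{\omega_t}\omega'_{\theta t}\le\theta x_\theta-ne^{x_\theta/n}\le-\tfrac1{2n}(x_\theta)_+^2 .
\]
For $0<\eps<1$, the function $G=H_1+\eps\int_0^1H_\theta\,d\theta$ therefore satisfies $G\le2tI$ and $\Box G\le-\eps G_+^2/(8nt^2)$. Lemma \ref{MP}(a) with $\delta\to0$ yields $G\le0$. Letting $\eps\to0$ gives $H_1\le0$, that is, $\varphi'-\varphi\le nt$.

Finally, $\Box(\varphi'-\varphi)\le x_1-ne^{x_1/n}+n\le0$. By Lemma \ref{MP}(b), $\varphi'-\varphi\le n\delta$ for $t\ge\delta$. Let $\delta\to0$.
\end{proof}

\subsection{Approximating solutions}
We exhaust $M$ by pseudoconvex domains, following Cheng and Yau \cite{CY}; see \cite{GLS} for the flow on such domains. Put
\[
D_k=\{f<k\},\qquad b_k=-\log(1-f/k)\ge0 .
\]
The functions $b_k$ decrease to $0$ in $C^\infty_\loc(M)$. For large $k$, the forms $\omega_{0,k}=\ddb(\psi+b_k)$ and $\eta_k=\omega+(n+1)\ddb b_k$ are positive on $D_k$. By \cite{CY}, they are complete, uniformly equivalent to each other, and of bounded geometry. Also $|db_k|$ and $|\ddb b_k|$ are bounded with respect to them. The function
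\[
F_k=\log\omega_{0,k}^n-(n+1)b_k-f-\log\omega^n
\]
is smooth on $\overline{D_k}$, and $\omega_{0,k}-t\Ric(\omega_{0,k})-t\,\ddb F_k=\omega_{0,k}+t\eta_k$.

By \cite[Theorem 4.1]{LZ}, the bounded curvature flow from $\omega_{0,k}$ exists as long as $\omega_{0,k}-t\Ric(\omega_{0,k})+\ddb F$ is uniformly equivalent to $\omega_{0,k}$ for some $F$ that is bounded with all covariant derivatives. So this flow is immortal. We call it the $k$-th \emph{approximating solution} of $\psi$, and denote its potential by $\varphi_k$, where $\varphi_k(0)=\psi+b_k$. It satisfies $R\ge-n/t$. On bounded time intervals it has bounded curvature and is uniformly equivalent to $\omega_{0,k}$. Hence
\begin{equation}\label{boundary}
\dot\varphi_k=(n+1)b_k+O(1),\qquad\varphi_k=(1+(n+1)t)b_k+O(1),
\end{equation}
with constants depending on $k$. In particular $\varphi_k\to+\infty$ at $\partial D_k$. The comparison principle gives
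\begin{equation}\label{monotone}
\varphi'\le\varphi_{k+1}\le\varphi_k\quad\text{on }D_k
\end{equation}
for every solution $\varphi'$ on $M$ of the same degree with $\varphi'(0)\le\psi$.

\section{Proof of long time existence theorem \ref{C}}\label{S4}
\subsection{Pluricanonical sections at every scale}
Assume condition (i), and let $\psi_\lambda$ be as in Lemma \ref{potentials}. It has degree $a_0/\lambda$.

\begin{prop}\label{sections}
Let $T>0$, $\varrho\ge3$ and $\eps>0$. There are $\Lambda$ and $\lambda_0$ such that, for every $\lambda\ge\lambda_0$, there exist $\sigma_0,\dots,\sigma_N\in H^0(M,K_M^m)$ with
\begin{equation}\label{goal}
\sup_{r<\varrho}|\sigma_i-s_i|_g\le\eps,\qquad
\int_M\Big(\sum|\sigma_i|^2\Big)^{\alpha_\lambda}e^{-\psi_\lambda/T}\le\Lambda,
\end{equation}
where $\alpha_\lambda:=(T+a_0/\lambda)/(mT)$.
\end{prop}
\begin{proof}
By the Cauchy estimates, we may decrease $\eps$ so that the first condition in \eqref{goal} implies
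\begin{equation}\label{close}
|v-\rho|\le1,\quad\ddb v\ge\tfrac12\ddb\rho\quad\text{on }\{r\le2\},\qquad v:=\tfrac1m\log\sum|\sigma_i|^2 .
\end{equation}
For $\varrho'\ge\varrho$, let $\mathcal S(\lambda,\varrho')$ be the statement that there are holomorphic sections on $\{r<\varrho'\}$ satisfying \eqref{goal}, with the integral taken over that set. By \eqref{psh}, $\mathcal S(\lambda,\varrho)$ holds with $\sigma_i=s_i$ if $\Lambda$ and $\lambda$ are large. We will find $L>1$, $\Lambda\ge1$ and $\lambda_0$ such that
\begin{equation}\label{step}
\mathcal S(L\lambda,\varrho')\ \Longrightarrow\ \mathcal S(\lambda,\sqrt L\varrho')\qquad\text{for all }\lambda\ge\lambda_0,\ \varrho'\ge\varrho .
\end{equation}
In the proof of \eqref{step}, the constants $c,C$ do not depend on $L,\Lambda,\lambda,\varrho'$. The parameter $\lambda$ is taken large depending on $L$ only.

\emph{Step 1: the weight.} Let $\sigma_i'$ be the sections on $U=\{r<\varrho'\}$ given by $\mathcal S(L\lambda,\varrho')$, and let $v'$ be the associated weight as in \eqref{close}. Write $\alpha=\alpha_\lambda$ and $\alpha'=\alpha_{L\lambda}$. Both decrease to $1/m$, so we may assume $\alpha<1$. The measure $\mu=\exp(m\alpha'v'-\psi_{L\lambda}/T)$ has mass at most $\Lambda$. Define
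\[
\Theta:=\frac1\alpha\Big(\frac{\Psi_L^*\psi_\lambda}T+(1-\alpha)\log\mu\Big),
\]
a weight of degree $m-1$ on $U$. By \eqref{scales}, $\Theta=\Theta_0+qv'$ with
\[
\Theta_0=\frac{(L-1+\alpha)\psi_{L\lambda}+h_{L,\lambda}}{\alpha T},\qquad q=\frac{(1-\alpha)m\alpha'}\alpha .
\]
So $\Theta$ is psh on all of $U$. As $\lambda\to\infty$ we have $q\to m-1$ and $\Theta_0\to pP$ in $L^1_\loc$, where $p=(m(L-1)+1)/T$. By \eqref{close}, $|\Theta-\Theta_0|\le C$ and $\ddb\Theta\ge c\,\omega$ on $\{r\le2\}$.

Let $c_0=\min_{r=1}P>0$. Fix $\delta<\frac12$ such that $P\le c_0/4$ on $\{r\le2\delta\}$. By \eqref{psh},
\begin{equation}\label{theta}
\int_{r\le2}e^{-\Theta_0}\omega^n\le C,\quad\int_{1\le r\le2}e^{-\Theta_0}\omega^n\le Ce^{-pc_0},\quad\sup_{r\le2\delta}\Theta_0\le\frac{pc_0}2 .
\end{equation}

\emph{Step 2: the new sections.} Fix a cutoff function $\chi$ that equals $1$ on $\{r\le1\}$ and is supported in $\{r<2\}$. By \eqref{hormander} and \eqref{theta}, we can solve $\bar\partial e_i=\bar\partial(\chi s_i)$ on $U$ with $\int_U|e_i|^2e^{-\Theta}\le Ce^{-pc_0}$. The sections $\hat\sigma_i=\chi s_i-e_i$ are holomorphic, and
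\begin{equation}\label{L2}
\int_U\sum|\hat\sigma_i|^2e^{-\Theta}\le C .
\end{equation}
Each $e_i$ is holomorphic on $\{r<2\delta\}$. So \eqref{theta} and the mean value inequality give $|e_i|_g\le Ce^{-pc_0/4}$ on $\{r\le\delta\}$.

Define $\sigma_i=L^{\kappa_i}\Psi_{1/L}^*\hat\sigma_i$ on $\{r<\sqrt L\varrho'\}$. If $\delta\sqrt L\ge\varrho$, then Lemma \ref{model} and \eqref{jac} give
\[
\sup_{r<\varrho}|\sigma_i-s_i|_g\le CL^Ce^{-pc_0/4}.
\]
Since $p$ grows linearly in $L$, we can now fix $L$ so that this is at most $\eps$.

\emph{Step 3: the mass.} By the definition of $\Theta$,
\[
\Big(\sum|\hat\sigma_i|^2\Big)^\alpha e^{-\Psi_L^*\psi_\lambda/T}=\Big(\sum|\hat\sigma_i|^2e^{-\Theta}\Big)^\alpha\mu^{1-\alpha}.
\]
Change variables by $\Psi_L$, and apply H\"older's inequality and \eqref{L2}. This gives
\[
\int_{r<\sqrt L\varrho'}\Big(\sum|\sigma_i|^2\Big)^\alpha e^{-\psi_\lambda/T}\le CL^C\Lambda^{1-\alpha}\le CL^C\Lambda^{1-1/m}.
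\]
The right side is at most $\Lambda$ once $\Lambda$ is large. This proves \eqref{step}.

\emph{Step 4: conclusion.} Fix $\lambda\ge\lambda_0$. Starting from $\mathcal S(L^j\lambda,\varrho)$ and applying \eqref{step} $j$ times, we obtain $\mathcal S(\lambda,L^{j/2}\varrho)$ for every $j$. The mean value inequality for $|\sigma_i|^{2\alpha}$ bounds these sections locally, uniformly in $j$. Montel's theorem and Fatou's lemma finish the proof.
\end{proof}

\subsection{A local estimate along the flow}
Call a weight of degree $d>0$ \emph{algebraic} if it has the form $\frac dm\log\sum|\sigma_i|^2$, with finitely many $\sigma_i\in H^0(M,K_M^m)$. The integrand in \eqref{goal} is $e^{(w-\psi_\lambda)/T}$, where $w$ is algebraic of degree $T+a_0/\lambda$. Below, $B_4$ is a coordinate ball of radius $4$ that is relatively compact in its chart, and the $B_j$ are the concentric balls. On $B_4$, weights are regarded as functions through this chart.

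\begin{prop}\label{local}
Let $0<t_1<t_2$, $T\ge4nt_2$, $T'=t_1/2$ and $A\ge1$. Let $\psi$ be a smooth strictly psh weight of degree $a>0$. Let $w$ be algebraic of degree $a+T$. Let $w'$ be either algebraic of degree $a+T'$, or equal to $\psi+\frac{T'}T(w-\psi)$. Assume that
\[
\int_Me^{(w-\psi)/T}\le A,\qquad\int_Me^{(w'-\psi)/T'}\le A,
\]
and that on $B_4$ we have $\psi\le A$, $\min(w,w')\ge-A$ and $\ddb w\ge A^{-1}\euc$. Then for all large $k$ and all $t\in[t_1,t_2]$, the approximating solutions of $\psi$ satisfy
\[
\|\varphi_k(t)\|_{L^1(B_3)}\le C,\qquad C^{-1}\euc\le\ddb\varphi_k(t)\le C\euc\quad\text{on }B_1,
\]
where $C$ depends only on $n,m,t_1,t_2,T,A$.
\end{prop}
\begin{proof}
Fix $k$ so large that $\overline{B_4}\subset D_k$ and $b_k\le1$ on $B_4$. Write $\varphi=\varphi_k$ and $\omega_t=\ddb\varphi$. Add small multiples of the $s_i$ to the lists of sections that define the algebraic weights. Then $w$ and $w'$ become smooth and strictly psh on $M$. The hypotheses still hold with $2A$ in place of $A$, with the integrals over $D_k$ and the pointwise bounds on $B_3$.

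Put $\beta=\ddb w$ and define functions on $D_k\times[0,\infty)$ by
\[
H=w-u-T\dot\varphi,\qquad H'=w'-u-T'\dot\varphi .
\]
Then $\Box H=-\tr_{\omega_t}\beta$ and $\Box H'\le0$. On bounded time intervals $\tr_{\omega_t}\beta$ is bounded, and by \eqref{boundary} both $H$ and $H'$ are bounded above and grow at most linearly in the distance. This justifies the heat kernel formulas below. Since $u\ge\psi$, at every time we have
\begin{equation}\label{exp}
\int_{D_k}e^{H/T}\omega_t^n=\int_{D_k}e^{(w-u)/T}\le2A,\qquad\int_{D_k}e^{H'/T'}\omega_t^n\le2A .
\end{equation}
By Lemma \ref{upper}, $\varphi\le C$ on $B_3\times[0,2t_2]$.

\emph{Step 1: integral bounds.} We have $\Box e^{H/T}\le-T^{-1}e^{H/T}\tr_{\omega_t}\beta$ and $\partial_t\omega_t^n\le\frac nt\omega_t^n$. Integrate against cutoff functions $\chi(b_k/j)$, whose Laplacians tend to $0$ uniformly as $j\to\infty$. With \eqref{exp}, this gives
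\[
\int_{t_2}^{2t_2}\!\!\int_{D_k}(\tr_{\omega_t}\beta)\,e^{(w-u)/T}\,dt\le2AT(1+n\log2).
\]
On $B_3$ we have $\tr_{\omega_t}\beta\ge ce^{-\dot\varphi/n}$ and $w-u\ge t\dot\varphi-C$. Since $t/T\le1/(2n)$, the integrand is at least $c\,\dot\varphi_-$ there. By \eqref{concave1}, $\int_{B_3}\dot\varphi_-(t)\le C$ for each $t\in[t_1,t_2]$.

The hypotheses give $\int_{B_3}e^{-\psi/T}\le C$, and \eqref{concave1} gives $\varphi\ge\psi+t\dot\varphi-nt$. Hence, for $t\in[t_1,t_2]$,
\begin{equation}\label{L1}
\int_{B_3}\big(\dot\varphi_-(t)+|\varphi(t)|\big)\le C,\qquad\int_{B_2}\tr_{\euc}\omega_t\le C ,
\end{equation}
with respect to Lebesgue measure. The second bound follows from the first by integration by parts.

\emph{Step 2: pointwise bounds in terms of entropy.} From now on, fix $t\in[t_1,t_2]$. For $x\in D_k$ and $s<t$, let $d\nu_s=\mathcal K(x,t;\cdot,s)\,\omega_s^n$ be the heat kernel measure of $\Box$ based at $(x,t)$. It is a probability measure. Put
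\[
Y(x)=\int\log\mathcal K(x,t;\cdot,t/2)\,d\nu_{t/2},\qquad Z=1+Y_+ .
\]
Jensen's inequality gives $\int F\,d\nu_{t/2}\le Y(x)+\log\int e^F\omega_{t/2}^n$ for integrable $F$. So by \eqref{exp},
\begin{equation}\label{jensen}
\int H\,d\nu_{t/2}\le CZ(x),\qquad H'(x,t)\le\int H'\,d\nu_{t/2}\le CZ(x).
\end{equation}
Let $x\in B_3$. We have $H'=w'-\varphi+(t-T')\dot\varphi-nt$ and $t-T'\ge t_1/2$. Therefore
\begin{equation}\label{volume}
\dot\varphi(x,t)\le CZ(x).
\end{equation}
As $H=w-\varphi-(T-t)\dot\varphi-nt$, it follows that $H(x,t)\ge-CZ(x)$. Duhamel's formula now gives
\[
\int_{t/2}^t\int\tr_{\omega_s}\beta\,d\nu_s\,ds=\int H\,d\nu_{t/2}-H(x,t)\le CZ(x).
\]
Choose $s\in(t/2,t)$ with $\int\tr_{\omega_s}\beta\,d\nu_s\le CZ(x)$.

The form $\beta$ is the pullback of a multiple of the Fubini--Study metric, with bisectional curvature at most $2m/T$. The parabolic Schwarz lemma \cite{ST} gives $\Box\log\tr_{\omega_t}\beta\le\frac{2m}T\tr_{\omega_t}\beta$. So $G=\log\tr_{\omega_t}\beta+\frac{2m}TH$ satisfies $\Box G\le0$, and it is bounded above. Using Jensen's inequality, $\Box H\le0$ and \eqref{jensen}, we get
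\[
G(x,t)\le\int G\,d\nu_s\le\log\big(CZ(x)\big)+\frac{2m}T\int H\,d\nu_{t/2}\le CZ(x).
\]
Thus $\tr_{\omega_t}\beta\le e^{CZ}$ at $x$. Together with \eqref{volume}, this yields
\begin{equation}\label{twosided}
e^{-CZ}\euc\le\omega_t\le e^{CZ}\euc\quad\text{on }B_3 .
\end{equation}
It remains to bound $Z$ on $B_1$.

\emph{Step 3: the entropy is bounded on average.} Up to an additive constant depending on $n$ and $t$, the function $-Y$ is the pointed Nash entropy. Since $R\ge-2n/t$ on $[t/2,t]$, Bamler's gradient and volume estimates \cite[Theorems 5.9 and 8.1]{Ba1} give
\begin{equation}\label{bamler}
|\nabla Y|_{g_t}\le C,\qquad\Vol_{g_t}B_{g_t}(y,d)\le C(d)\,e^{-Y(y)}\qquad(y\in D_k,\ d>0),
\end{equation}
with constants depending only on $n,t_1,t_2$ and $d$. These estimates hold for complete flows with bounded curvature on compact time intervals \cite[Appendix A]{Ba2}.

Joining points of $B_2$ by straight segments and using \eqref{L1}, we find
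\[
\int_{B_2}\int_{B_2}d_{g_t}(x,y)\,dx\,dy\le C\int_{B_2}(\tr_{\euc}\omega_t)^{1/2}\le C .
\]
Choose $y$ with $\int_{B_2}d_{g_t}(x,y)\,dx\le C$. By Chebyshev's inequality and \eqref{L1}, the points of $B_2$ with $d_{g_t}(\cdot,y)<C$ and $\dot\varphi(t)\ge-C$ fill at least half of $B_2$. So $\Vol_{g_t}B_{g_t}(y,C)\ge c$. Now \eqref{bamler} gives $Y(y)\le C$, and then $\int_{B_2}Z\le C$.

\emph{Step 4: length and area.} Fix $x\in B_1$. Let $d\xi$ be the probability measure on the unit sphere of $\C^n$ that is invariant under rotations. Put $\overline Z(\varrho)=\int Z(x+\varrho\xi)\,d\xi$. By \eqref{bamler} and \eqref{L1},
\[
\int_0^1\overline Z'(\varrho)^2\varrho\,d\varrho\le C\int\!\!\int_0^1|\xi|^2_{g_t(x+\varrho\xi)}\,\varrho\,d\varrho\,d\xi=C'\int_{|z-x|<1}\tr_{\euc}\omega_t\le C .
\]
The equality holds because both of its integrals are dimensional multiples of the derivative at $\varrho=1$ of $\int\varphi(x+\varrho\xi,t)\,d\xi$. For the first, use Green's formula on each complex line through $x$. For the second, use it on the ball.

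By Step 3, $\overline Z(\varrho_1)\le C$ for some $\varrho_1\in[\frac12,1]$. The Cauchy--Schwarz inequality then gives
\[
\overline Z(\varrho)\le C+C\sqrt{\log(1/\varrho)}\qquad(0<\varrho\le\tfrac12).
\]
On the other hand, \eqref{twosided} and \eqref{bamler} show that the Euclidean gradient of $Z$ is at most $e^{C_1Z}$ on $B_3$, for a constant $C_1$. So $|Z-Z(x)|\le1$ within distance $\varrho_0=\frac12e^{-C_1(Z(x)+1)}$ of $x$. Taking $\varrho=\varrho_0$ gives $Z(x)\le C+C\sqrt{Z(x)}$. Hence $Z(x)\le C$, and \eqref{twosided} completes the proof.
\end{proof}

\subsection{Existence and completeness}
\begin{prop}\label{existence}
Under condition \textnormal{(i)}, the approximating solutions of the weight \eqref{psi} converge in $C^\infty_\loc(M\times[0,\infty))$ to a maximal solution $\varphi$.
\end{prop}
\begin{proof}
Fix $B_4$ and $0<t_1<t_2$. Apply Proposition \ref{sections} with $T=1$, $\varrho=3$ and $\eps$ as in \eqref{close}. Take $\lambda\ge\max(\lambda_0,4nt_2)$ so large that $\overline{B_4}\subset\{r<2\sqrt\lambda\}$, and pull the sections back by $\Psi_{1/\lambda}$. We obtain an algebraic weight $w$ of degree $a_0+\lambda$, smooth and strictly psh near $\overline{B_4}$, with
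\[
\int_Me^{(w-\psi+h)/\lambda}<\infty,\qquad h=\lambda\Psi_{1/\lambda}^*h_\lambda .
\]
The weights $\psi$ and $\psi-h$ have the same approximating metrics. Apply Proposition \ref{local} to $\psi-h$, with $T=\lambda$ and the second choice of $w'$. It bounds these metrics from both sides on $B_1\times[t_1,t_2]$, uniformly in $k$.

Near $t=0$ we use pseudolocality \cite[Theorem 10.3]{Pe}, \cite{Lu}. For complete flows of bounded curvature, it says that curvature and volume bounds on an initial ball give a curvature bound at its centre for a definite time. Since $\omega_{0,k}\to\omega_0$ locally smoothly, the curvatures are uniformly bounded on each compact set for a short time. Shi's local estimates then bound all derivatives up to $t=0$.

For $t>0$, local two-sided bounds on a K\"ahler-Ricci flow imply interior bounds on all its derivatives \cite{SW}. So the decreasing sequence $\varphi_k$ converges locally smoothly. The limit has $R\ge-n/t$, and it is maximal by \eqref{monotone}.
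\end{proof}

\begin{lemma}\label{distance}
In the setting of Proposition \ref{existence}, let $\psi'$ be a smooth psh weight with the same degree as $\psi$. Assume that $\psi-\psi'\ge ce^{\gamma\ell}-A$ with $c,\gamma>0$. Then for all $x,y\in M$ and $t>0$,
\begin{equation}\label{harnack}
\gamma\ell(x)\le\log\frac{u(y,t)-\psi'(y)+A}c+\frac{d_{g_t}(x,y)^2}{2t}.
\end{equation}
In particular, $g_t$ is complete.
\end{lemma}
\begin{proof}
Lengths of fixed curves converge as $k\to\infty$, so it suffices to prove \eqref{harnack} for each approximating solution. Let $\mathcal H_{s,t}$ be its heat operator. Put $h=e^{\gamma\ell}$ and $h_s=\mathcal H_{0,s}h$. On $D_k$, the function $\ell$ is bounded with $\Box\ell\le0$, while $u-\psi'$ is bounded below with $\Box(u-\psi')\ge0$. Hence
\[
\gamma\ell\le\mathcal H_{0,t}\log h,\qquad ch_t-A\le u(t)-\psi' .
\]
We join these by the standard log-Harnack argument (see \cite{FW}). Let $z\colon[0,t]\to D_k$ be a minimizing $g_t$-geodesic from $x$ to $y$. Along the flow, Bochner's formula gives $|\nabla\mathcal H_{s,t}F|\le\mathcal H_{s,t}|\nabla F|$. Therefore
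\[
\frac d{ds}(\mathcal H_{s,t}\log h_s)(z(s))\ge\mathcal H_{s,t}\Big(\tfrac12|\nabla\log h_s|^2-|\dot z|\,|\nabla\log h_s|\Big)\ge-\tfrac12|\dot z|^2 .
\]
Integration gives $\mathcal H_{0,t}\log h(x)\le\log h_t(y)+d_{g_t}(x,y)^2/(2t)$, and \eqref{harnack} follows. Since $\ell$ is proper, $g_t$-bounded sets are relatively compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Propositions \ref{existence} and \ref{completemax} give the first two assertions. For the last one we may assume $\gamma<1$, and we apply Lemma \ref{distance}. In the first case of \eqref{growth}, take $\psi'=\psi-c'f^\gamma$ with $c'$ small. It is psh because $\ddb f^\gamma\le Cf^{\gamma-1}\omega$. In the second case, take $\psi'=a_0\rho$ and use $\rho\le C(1+\ell)$.
\end{proof}

\section{Proof of convergence theorem \ref{A}}\label{S5}
\subsection{Limits of rescaled solutions}
Assume condition (i). Let $\varphi^\lambda=S_\lambda\varphi-h_\lambda$ be the maximal solution with initial weight $\psi_\lambda$. The metric $\ddb\psi_\lambda$ also satisfies (i), so $\varphi^\lambda$ is the limit of the approximating solutions of $\psi_\lambda$.

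\begin{prop}\label{limit}
As $\lambda\to\infty$, the potentials $\varphi^\lambda$ converge in $C^\infty_\loc(M\times(0,\infty))$ to a solution $\phi_P$ of \eqref{MA} that depends only on $P$. It satisfies $S_L\phi_P=\phi_P$ for all $L>0$, and $\phi_P(t)\to P$ locally uniformly as $t\to0$.
\end{prop}
\begin{proof}
\emph{Step 1: compactness.} Fix $B_4$ and $0<t_1<t_2$. Apply Proposition \ref{sections} twice, with parameters $4nt_2$ and $t_1/2$, taking $\varrho$ large and $\eps$ small. Together with \eqref{psh}, this verifies the hypotheses of Proposition \ref{local} for $\psi_\lambda$, with one constant $A$ for all large $\lambda$. By \cite{SW}, the $\varphi^\lambda$ are then bounded in $C^\infty_\loc(M\times(0,\infty))$ as $\lambda\to\infty$, and their metrics are locally bounded below.

Let $\mathcal F$ be the set of subsequential limits. It is nonempty and bounded in $C^\infty_\loc$. Its elements solve \eqref{MA} and have degree $t$ at time $t$. By \eqref{scales}, $S_L\varphi^\lambda=\varphi^{L\lambda}+h_{L,\lambda}/L$, so $\mathcal F$ is invariant under every $S_L$. If two initial metrics with the same $P$ are given, we let $\mathcal F$ be the union of their two sets. It has the same properties.

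\emph{Step 2: initial values.} Pass to the limit in \eqref{concave2} and in Lemma \ref{upper}, using \eqref{psh}. For $\phi\in\mathcal F$ and $0<t\le1$, on any coordinate ball $B$ we get
\[
(1-t)P+t\phi(1)+nt\log t\le\phi(t)\le\sup_BP+V_B(t).
\]
The function $P$ is continuous and $B$ can be taken small. So $\phi(t)\to P$ as $t\to0$, uniformly on compact sets and uniformly in $\phi\in\mathcal F$.

\emph{Step 3: uniqueness.} Fix $\theta\in(0,1)$. For $\phi\in\mathcal F$, the weight $\phi^\theta(t)=\theta\phi(t/\theta)+nt\log\theta$ solves \eqref{MA}, has degree $t$, and tends to $\theta P$ as $t\to0$. Recall that $P>0$ on $\{r=1\}$. By Step 2 there is $t_\theta>0$ such that $\phi_1^\theta<\phi_2$ on $\{r=1\}\times(0,t_\theta]$ for \emph{all} $\phi_1,\phi_2\in\mathcal F$. Since $\theta P\le P$, the comparison principle gives
\[
\phi_1^\theta\le\phi_2\quad\text{on }\{r\le1\}\times(0,t_\theta].
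\]
Apply this to $S_L\phi_1$ and $S_L\phi_2$, and note that $(S_L\phi)^\theta=S_L(\phi^\theta)$. We obtain $\phi_1^\theta\le\phi_2$ on $\{r\le\sqrt L\}\times(0,Lt_\theta]$. Letting $L\to\infty$ and then $\theta\to1$ gives $\phi_1\le\phi_2$. So $\mathcal F$ has exactly one element, and all the assertions follow.
\end{proof}

\subsection{The converse}
The next statement is local and makes no assumption on the K\"ahler class.

\begin{prop}\label{converse}
Let $(\omega_t)_{t\ge0}$ be a smooth solution on $M$ with $R\ge-n/t$. Suppose that its normalization converges in $C^\infty_\loc(M)$ to a K\"ahler form $\omega_\infty$. Then $\lambda^{-1}\Psi_\lambda^*\omega_0$ and $\lambda^{-1}\Psi_\lambda^*\omega_\infty$ converge as currents when $\lambda\to\infty$, and they have the same limit.
\end{prop}
\begin{proof}
By \eqref{normalization}, the solutions $\omega^\lambda_t=\lambda^{-1}\Psi_\lambda^*\omega_{\lambda t}$ converge to $t\Psi_{1/t}^*\omega_\infty$ in $C^\infty_\loc(M\times(0,\infty))$. On a coordinate ball, choose smoothly convergent potentials $\varphi^\lambda(1)$ of $\omega^\lambda_1$. Extend them to all $t\ge0$ by integrating $\dot\varphi^\lambda=\log(\omega_t^\lambda)^n$. For $t>0$ they converge smoothly to a potential $\phi(t)$ of $t\Psi_{1/t}^*\omega_\infty$.

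By \eqref{concave1} at $t=1$, the psh functions $\varphi^\lambda(0)$ are locally uniformly bounded above. By Lemma \ref{upper} at $t=1$, no subsequence tends locally uniformly to $-\infty$. So they are precompact in $L^1_\loc$. Let $\psi_*$ be a psh subsequential limit. By \eqref{concave2}, Lemma \ref{upper} and Hartogs' lemma, on every smaller ball $B$ we have
\[
(1-t)\psi_*+t\phi(1)+nt\log t\le\phi(t)\le\sup_{\overline B}\psi_*+V_B(t)\qquad(0<t<1).
\]
Since $\psi_*$ is upper semicontinuous, $\phi(t)\to\psi_*$ pointwise as $t\to0$. By dominated convergence, the same holds in $L^1_\loc$. So $\psi_*$ does not depend on the subsequence, and both families of currents converge to $\ddb\psi_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We first construct $g_P$. The weight $P+\rho$ is continuous and strictly psh. By Richberg's theorem \cite{Ri}, there is a smooth strictly psh weight $\psi$ of degree $1$ with $0\le\psi-(P+\rho)\le1$. By Lemma \ref{model}, $\rho_\lambda:=\lambda^{-1}\Psi_\lambda^*\rho\to0$ locally uniformly. Hence $\psi_\lambda=\lambda^{-1}\Psi_\lambda^*\psi\to P$ locally uniformly, and $\ddb\psi$ satisfies (i). So $\phi_P$ is defined for every cone potential. Let $g_P$ be the metric with K\"ahler form $\omega_P=\ddb\phi_P(1)$.

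Invariance under the $S_L$ gives $\ddb\phi_P(t)=t\Psi_{1/t}^*\omega_P$. Differentiating at $t=1$ shows that $g_P$ satisfies \eqref{soliton}. Next, $\psi_\lambda-\rho_\lambda\ge P\ge ce^\ell-A$, with $c$ and $A$ independent of $\lambda$. Apply \eqref{harnack} to $\varphi^\lambda$ at $t=1$, with $\psi'=\rho_\lambda$ and $y$ fixed, and let $\lambda\to\infty$. We get $\ell\le C+\frac12d_{g_P}(\cdot,y)^2$. So $g_P$ is complete.

Now let $\omega_0$ be as in \eqref{data}. If (i) holds, then Theorem \ref{C} gives the immortal maximal solution. For $\lambda=e^\tau$ we have $\tilde\omega(\tau)=\ddb\varphi^\lambda(1-1/\lambda)$, which tends to $\omega_P$ by Proposition \ref{limit}. This is (ii). If (ii) holds, then Proposition \ref{converse} gives (i), because $\lambda^{-1}\Psi_\lambda^*\omega_P=\ddb\phi_P(1/\lambda)\to\ddb P$.

Let $(M,g',X)$ be an AC expander with K\"ahler form $\omega'$ and soliton potential $f'$, and put $P=r'^2/2$. Then $\omega'=\ddb(f'+\log\omega'^n)$ is of the form \eqref{data}. Since $f'-P$ is bounded, \eqref{jac} applied to $g'$ shows that $\lambda^{-1}\Psi_\lambda^*(f'+\log\omega'^n)\to P$ locally uniformly. So $\omega'$ satisfies (i). The self-similar solution starting from $\omega'$ is complete, hence maximal, and its normalization is constant. Therefore $g'=g_P$.

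Finally, suppose that $P$ is smooth, strictly psh and $JX$-invariant on $M\setminus E$. Then $\ddb P$ is a K\"ahler cone metric on $\mathcal C$, with radial function $\sqrt{2P}$ and radial vector field $X$. The resolution $\pi$ is equivariant and $K_M$ is positive. So \cite[Theorem A]{CD} provides an AC expander $(M,g',X)$ with this asymptotic cone. By the previous paragraph, $g_P=g'$.
\end{proof}

\subsection{Applications}
\begin{proof}[Proof of Corollary \ref{B}]
(a) On compact subsets of $M\setminus E$, the volume form $\Psi_\lambda^*\omega^n$ is comparable to $\lambda^n\omega^n$. So the hypothesis gives $\lambda^{-1}\Psi_\lambda^*\psi\to r^2/2$ in $L^1_\loc(M\setminus E)$. These psh weights are also uniformly bounded above near $E$, by the maximum principle on small discs whose boundaries avoid the analytic set $E$. Hence they converge in $L^1_\loc(M)$, and Theorem \ref{A} applies.

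(b) Completeness follows from Theorem \ref{C}. Let $\phi$ be the potential of the self-similar solution starting from $\omega$, with $\phi(0)=f+\log\omega^n$. Both $\varphi$ and $\phi$ are limits of their approximating solutions, so \eqref{monotone} gives $|\varphi-\phi|\le\sup|\psi_0|$. For $\lambda\ge2$ and $s\in[\frac12,1]$, put
\[
v(s)=(S_\lambda\varphi-S_\lambda\phi)(s-1/\lambda),\qquad\hat\omega_s=s\Psi_{1/s}^*\omega .
\]
Then $|v|\le C/\lambda$ and $\partial_sv=\log\big((\hat\omega_s+\ddb v)^n/\hat\omega_s^n\big)$. Every point of $M$ is the centre of a holomorphic chart of uniform size in which $\hat\omega_s$ is uniformly equivalent to $\euc$ and has uniformly bounded derivatives.

We now use Y.~Wang's parabolic version \cite{Wa} of Savin's theorem. It concerns degenerate parabolic equations that are smooth and uniformly parabolic near the zero solution. It states that every solution with sufficiently small $L^\infty$ norm has small interior $C^{2,\alpha}$ norm. Our operator extends to a degenerate parabolic one on all matrices after truncation from below, and the constants do not depend on the truncation. With the Schauder estimates, we get $|(\nabla^g)^kv(1)|\le C_k/\lambda$ on $M$ for large $\lambda$. Finally, $\ddb v(1)=\tilde\omega(\log\lambda)-\omega$.
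\end{proof}

\begin{example}\label{example}
Let $g$ be the Gaussian soliton on $\C^n$. Let $\chi$ be a cutoff function supported in the unit ball and equal to $1$ on $\{|y|\le\frac12\}$. Choose points with $|p_j|=4^j$ and numbers $\eps_j\in(0,1)$. Put
\[
y_j=\frac{z-p_j}j,\qquad\psi_0=\kappa\sum_{j\ge1}j^2\chi(y_j)\log(|y_j|^2+\eps_j).
\]
For a small $\kappa>0$ independent of the $\eps_j$, we have $\omega_0=\omega+\ddb\psi_0\ge\frac12\omega$. The $j$-th term has $L^1$ norm $O(j^{2n+2})$. By Theorem \ref{C} and Corollary \ref{B}(a), the maximal solution is complete and its normalization converges to $g$.

Lemma \ref{upper} gives $\varphi(t)\le C(t)(1+|z|^2)$, independently of the $\eps_j$. Consider the region $|y_j|\le\frac12$, $0\le t\le\kappa j^2/(2n)$. For a large $C_j$ independent of the $\eps_i$, the function
\[
(\kappa j^2-nt)\log(|y_j|^2+\eps_j)+C_j(1+t)
\]
is a supersolution of \eqref{MA} there, and it dominates $\varphi$ on the parabolic boundary. So we can choose $\eps_j$ such that $\varphi(p_j,t)\le-|p_j|^3$ for $t\le\kappa j^2/(2n)$.

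Suppose that $\omega_t\le C\omega$ for some $t$. Then $C(t)(1+|z|^2)-\varphi(t)$ is nonnegative and has bounded Laplacian. By Harnack's inequality it grows at most quadratically, which contradicts the values at the $p_j$. Hence $\omega_t$ is not uniformly equivalent to $\omega$ at any time.
\end{example}

\end{document}
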